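\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}

\newcommand{\mc}{\mathcal}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\pl}{\partial}
\newcommand{\x}{\times}
\newcommand{\cjg}{\langle}
\newcommand{\cjd}{\rangle}
\newcommand{\demi}{\tfrac{1}{2}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Sharp bounds on resonances]{Sharp bounds on the number of resonances for geometrically finite hyperbolic manifolds}
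\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the number $N(R)$ of resonances in a disc of radius $R$ for every geometrically finite manifold $\Gamma\backslash\hh^{n+1}$, and we show that the bound is attained for every type of cusp of non-maximal rank. For rational or Diophantine cusps, and always in dimension $3$, it is the optimal estimate $N(R)=O(R^{n+1})$. In each dimension $n+1\geq 4$ we give examples where $N(R)$ grows faster than any prescribed function.
\end{abstract}
\maketitle

\section{Introduction}

This paper determines how many resonances a geometrically finite hyperbolic manifold $X=\Gamma\backslash\hh^{n+1}$ with given cusps can have. Resonances are the poles of the meromorphic continuation of
\[R(\la):=(\Delta_X-\la(n-\la))^{-1}:L^2_{comp}(X)\to L^2_{loc}(X),\]
and $N(R)$ is the number of those in $\{|\la-\frac n2|\leq R\}$, counted with multiplicity.

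The bound $N(R)=O(R^{n+1})$ is due to Guillop\'e-Zworski \cite{GZ1} for surfaces and to Patterson-Perry \cite{PP} for convex co-compact groups. See \cite{GZ2,CV,B} for conformally compact manifolds which are hyperbolic near infinity. For cusps of non-maximal rank, Guillarmou \cite{G} obtained the continuation of $R(\la)$ and the bound $O(R^{n+2})$ when the parabolic subgroups are lattices of translations. Guillarmou-Mazzeo \cite[Th.~1.1]{GM} then proved that $R(\la)$ extends meromorphically to $\cc$, with poles of finite rank, for all geometrically finite $X$; we use this result throughout. They suggested that polynomial growth of $N(R)$ might require a Diophantine condition. The best estimate known to us is that of Borthwick-Guillarmou \cite{BG}. Under such a condition it reads
\[N(R)=O\big(R^{n+1}(\log R)^{n+2}\big),\]
and without it their bound can grow arbitrarily fast. They left two questions open: whether the logarithm can be removed, even for rational cusps, and whether the fast growth in the general bound can be avoided. We answer both.

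Let us describe the quantity which governs the result. By Bieberbach's theorem, the group of a cusp of rank $k$ has a subgroup of finite index which acts on the horosphere $\rr^n=\rr_y^{n-k}\x\rr_z^k$ by
\begin{equation}\label{screw}
\gamma_\ell(y,z)=(A_\ell y,z+\ell),\qquad \ell\in\Lambda.
\end{equation}
Here $\Lambda\subset\rr^k$ is a lattice and $A:\Lambda\to O(n-k)$ is a homomorphism, the \emph{holonomy}. We fix such a subgroup for each cusp. Let $\Lambda^*:=\{\omega;\ \omega\cdot\Lambda\subset2\pi\zz\}$. The joint eigenvalues of the $A_\ell$ are $e^{i\theta_j\cdot\ell}$ with $\theta_1,\dots,\theta_{n-k}\in\rr^k/\Lambda^*$. For $\beta\in\nn_0^{n-k}$ we consider the coset $\theta_\beta:=\sum_j\beta_j\theta_j$ and its norm $\|\theta_\beta\|:=\min_{\omega\in\theta_\beta}|\omega|$, and we set
\[D_A(R):=\sum_{|\beta|\leq R,\ \theta_\beta\neq0}\log^+\frac1{\|\theta_\beta\|},\qquad D_X(R):=\sum_{\text{cusps of }X}D_A(R).\]

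\begin{theo}\label{upper}
Let $X=\Gamma\backslash\hh^{n+1}$ be a geometrically finite hyperbolic manifold. There is $C>0$ such that for all $R\geq1$
\[N(R)\leq C\big(R^{n+1}+R\,D_X(5R)\big).\]
\end{theo}

The sum $D_A(R)$ has $O(R^{n-k})$ terms, which gives the

\begin{cor}\label{dioph}
Assume that each cusp, of rank $k$ say, satisfies $\|\theta_\beta\|\geq e^{-C|\beta|^k}$ whenever $\theta_\beta\neq0$. Then $N(R)=O(R^{n+1})$.
\end{cor}

The hypothesis holds when the holonomies have finite image, hence for the manifolds of \cite{G} and for all geometrically finite $3$-manifolds. It is also much weaker than the Diophantine condition of \cite{BG}, which amounts to $\|\theta_\beta\|\geq c|\beta|^{-C}$ for $\theta_\beta\neq 0$.

Neither term in Theorem \ref{upper} can be improved, whatever the holonomy. Given $A:\zz^k\to O(n-k)$, we say that a cusp of rank $k$ has \emph{type $A$} if its holonomy is $A\circ\iota$ for an injective homomorphism $\iota:\Lambda\to\zz^k$.

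\begin{theo}\label{sharp}
Let $1\leq k<n$ and let $A:\zz^k\to O(n-k)$ be any homomorphism. There is a geometrically finite manifold $X=\Gamma\backslash\hh^{n+1}$ of infinite volume, with cusps, all of type $A$, such that for some $c>0$ and all large $R$
\[N(R)\geq c\big(R^{n+1}+R\,D_X(R/3)\big).\]
Moreover, $N(R)=O(R^{n+1})$ holds for all geometrically finite manifolds whose cusps have type $A$ if and only if $D_A(R)=O(R^n)$.
\end{theo}

Finally, no bound at all holds without an arithmetic hypothesis.

\begin{theo}\label{wild}
Let $n\geq3$ and let $\Phi:\rr^+\to\rr^+$ be non-decreasing. There is a geometrically finite manifold $\Gamma\backslash\hh^{n+1}$, with $\Gamma$ free on two generators, such that $N(R)\geq\Phi(R)$ for all large $R$.
\end{theo}

The lower bounds concern particular manifolds. They cannot hold for all $X$, since a model cusp has only $O(R^{n-k+1})$ resonances \cite{BG}.

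The upper bound starts, as in \cite{GZ2,G,BG}, by gluing model resolvents with quasi-analytic cut-off functions. We do not improve this first parametrix by the indicial equation. Instead we keep error terms which are powers of $x$ times smooth functions of $x^2$, somewhat in the spirit of Vasy \cite{V}, and we take the determinant on a space of holomorphic functions, as is done for transfer operators \cite{F}. The gain of one dimension for kernels solving the eigenvalue equation goes back to \cite{CV}, and the need for a sharp bound on the ranks of the model residues was pointed out in \cite{BG}. The main new step is in the cusps. Ewald's method of summation \cite{E}, with a splitting point proportional to $R$, writes the large part of the model resolvent as a sum of rank one operators, and we count each with its own norm. The lower bounds come from flat bundles over manifolds of finite volume. There, a character which is almost trivial on a cusp produces many eigenvalues, a phenomenon related to the one studied by Selberg \cite{S}.

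The multiplicity $m(\la_1)$ of a resonance is the dimension of the sum of the ranges of the polar Laurent coefficients of $R(\la)$ at $\la_1$. Our lower bounds are proved for the rank of the residue, so the theorems hold with that convention too. We write $\mu_l(S)$ for the singular values of $S$ and $\ld(S):=\log\det(1+|S|)$. For trace class operators one has \cite{SS}
\begin{equation}\label{subadd}
\ld(S_1+S_2)\leq\ld(S_1)+\ld(S_2).
\end{equation}
We set $s:=\la-\frac n2$, $d:=n-k$, $(a)_j:=a(a+1)\cdots(a+j-1)$ and $\cjg a\cjd:=(1+|a|^2)^{1/2}$. The products $Y\cdot Y'$ and $Y^2=Y\cdot Y$ are complex bilinear. The letter $N$ alone denotes a large integer, and the constants $C,c>0$ never depend on $N$ or $\la$.

\section{Geometry of the manifold}

We refer to \cite{Bow} and \cite[Sec.~2]{GM} for the facts recalled here. The group $\Gamma$ is discrete and torsion free, with domain of discontinuity $\Omega_\Gamma$. Geometric finiteness means that $\bar X:=\Gamma\backslash(\hh^{n+1}\cup\Omega_\Gamma)$ is the union of a compact set and finitely many cusp neighbourhoods. We use the half-space model with metric $x^{-2}(dx^2+dY^2)$ and write $\bar H:=[0,\infty)_x\x\rr^n_Y$.

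\subsection{The cusp neighbourhoods}
A cusp neighbourhood $U_i\subset\bar X$ of rank $k\in[1,n]$ is isometric to $\{x^2+|y|^2>r_i^2\}$ in the model $\bar X_i:=\Gamma_i\backslash\bar H$. Here $Y=(y,z)$ and $\Gamma_i$ is a group of Euclidean isometries containing (\ref{screw}) with finite index. The complement of $U_i$ in $\bar X_i$ is compact.

Let $(e_j)$ be an orthonormal basis of $\cc^d$ with $A_\ell e_j=e^{i\theta_j\cdot\ell}e_j$. The linear coordinates $\eta_j:=y\cdot e_j$ and $\eta_j':=y'\cdot\bar e_j$ satisfy
\begin{equation}\label{eta}
y\cdot A_\ell y'=\sum_je^{i\theta_j\cdot\ell}\eta_j\eta'_j,\qquad \eta^\beta(A_\ell y)=e^{-i\theta_\beta\cdot\ell}\eta^\beta(y).
\end{equation}
The choice of $\Lambda$ has little effect on $D_A$.

\begin{lem}\label{comm}
Let $\iota:\Lambda'\to\Lambda$ be an injective homomorphism of lattices of $\rr^k$, with image of index $m$, and let $A'=A\circ\iota$. Then for $R\geq1$
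\[D_A(R)-CR^d\leq D_{A'}(R)\leq D_A(mR)+CR^d.\]
\end{lem}
\begin{proof}
A linear change of variable in $\rr^k$ modifies each term by $O(1)$, so we may assume $\Lambda'\subset\Lambda$. The projection $\rr^k/\Lambda^*\to\rr^k/\Lambda'^*$ sends $\theta_\beta$ to $\theta'_\beta$. Multiplication by $m$ maps $\rr^k/\Lambda'^*$ to $\rr^k/\Lambda^*$ and sends $\theta'_\beta$ to $\theta_{m\beta}$. Both maps are similarities near $0$, and the cosets outside a fixed neighbourhood of $0$ contribute $O(R^d)$.
\end{proof}

\subsection{The regular neighbourhoods}
We cover the rest of $\bar X$, interior points included, by finitely many open sets $U_i$ isometric to bounded open subsets of $\bar X_i:=\bar H$, and we put $\Gamma_i:=\{1\}$ for them. We arrange that $U_1$ is regular and contains a closed ball $\mc O\subset X$ which meets no other $U_i$. In all cases $x_i$ denotes the function $x$ on $U_i$, and $R_i(\la)$ the resolvent on $\Gamma_i\backslash\hh^{n+1}$.

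\subsection{Analytic structure, cut-off functions}\label{cutoff}
From now on we use the coordinates $w=(v,Y)$ on $\bar H$, with $v:=x^2$. Then
\begin{equation}\label{P}
(\Delta-\la(n-\la))x^\la=x^{\la+2}P(\la),\qquad P(\la):=-4v\pl_v^2-4(s+1)\pl_v+\Delta_Y,
\end{equation}
where $\Delta_Y=-\sum\pl_{Y_j}^2$. The inversion reads $(v,Y)\mapsto(v(v+Y^2)^{-2},Y(v+Y^2)^{-1})$ and multiplies $x$ by $(v+Y^2)^{-1}$. Hence all changes of charts on $\bar X$ are real analytic in $(v,Y)$ up to the boundary, and the ratios $x_i/x_j$ are positive and real analytic.

On a compact subset of a chart, let $\|F\|_p:=\max_{|\alpha|\leq p}\sup|\pl_w^\alpha F|/\alpha!$. If $\kappa$ is a fixed analytic map and $u$ is holomorphic in a fixed complex neighbourhood, then for $p\geq1$
\begin{equation}\label{rules}
\begin{gathered}
\|FG\|_p\leq C^p\|F\|_p\|G\|_p,\qquad \|\pl F\|_p\leq C^p\|F\|_{p+1},\\
\|u\|_p\leq C^p\sup|u|,\qquad\|F\circ\kappa\|_p\leq C^p\|F\|_p.
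\end{gathered}
\end{equation}
The first three follow from the formulae of Leibniz and Cauchy. For the last one, replace $F$ by its Taylor polynomial of order $p$ at a point. This polynomial is bounded by $2^{n+1}\|F\|_p$ on the complex polydisc of radius $\demi$, and Cauchy's formula applies.

A sequence of smooth functions $\phi=\phi^{(N)}$ with values in $[0,1]$ is called \emph{admissible} if $\|\phi\|_2\leq C$ and $\|\phi\|_{2N+2}\leq C^N$ on each compact subset of each chart. By (\ref{rules}) this class is stable under products and under $\phi\mapsto1-\phi$. Given a compact set $K$ in an open set $U$, there is an admissible $\phi$ equal to $1$ on a fixed neighbourhood of $K$ and supported in a fixed compact subset of $U$. Indeed, in a chart one takes the functions of \cite[Th.~1.4.2]{H}, which satisfy $|\pl^\alpha\phi|\leq(CN)^{|\alpha|}$ for $|\alpha|\leq2N+2$, and convolves them with a fixed mollifier. In general one takes $1-\prod(1-\phi_a)$ for finitely many such $\phi_a$. For a cusp we use $1-\phi$, where $\phi$ is constructed on $\bar X_i$ with $K\supset\bar X_i\setminus U_i$.

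This gives admissible $\phi_i$ supported in $U_i$ such that the sets $\{\phi_i=1\}$ cover $\bar X$. We put $\chi_i:=\phi_i\prod_{j<i}(1-\phi_j)$ and choose larger admissible functions $\chi_i^L$ in the same way. Thus there are closed subsets $V_i\subset U_i$ of $\bar X$ and compact sets $S_i\subset U_i\setminus V_i$, independent of $N$, with
\begin{equation}\label{partition}
\begin{gathered}
\sum_i\chi_i=1,\qquad\supp\chi_i\subset V_i,\qquad\chi_i^L=1\text{ on }V_i,\\
\supp\chi_i^L\subset U_i,\qquad\supp\nabla\chi^L_i\subset S_i.
\end{gathered}
\end{equation}

\section{Parametrix and estimates}

The parametrix will be $\sum_i\chi_i^LR_i(\la)\chi_i$. Its error term is compactly supported in $\bar X$ in the left variable, so we only need the model resolvents between disjoint compact sets.

Fix a model $\bar X_i$, a compact set $W\subset\bar X_i$, and a point $w_0\in\bar H$ whose projection is not in $W$. Let $D_i:=D_A$ for a cusp and $D_i:=0$ otherwise. Let $\mc C_N(W)$ be the Banach space of functions $F$ on $\bar X_i$ supported in $W$ such that $\pl_v^pF$ is continuous for $p\leq2N$, with norm $|F|_N:=\max_{p\leq2N}\sup|\pl_v^pF|/p!$. For a polydisc $\dd\subset\cc^{n+1}$, we write $t\dd$ for the concentric dilate, and $H^\infty(\dd)$, $A^2(\dd)$ for the spaces of bounded and of square integrable holomorphic functions. Finally
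\[\Omega_N:=\{\la\in\cc;\ |\la|\leq N+1,\ \dist(\la,\demi\zz)\geq\tfrac18\}.\]

\begin{prop}\label{model}
Let $\dd$ be a small enough polydisc centred at $w_0$. For all large $N$ there are bounded operators $M(\la):\mc C_N(W)\to H^\infty(2\dd)$, meromorphic in $\{|\la|<N\}$, with the following properties there.
\begin{itemize}
\item[(i)] If $\Re\la>n$, then $M(\la)F=x^{-\la}R_i(\la)(x^{\la+2}F)$ at the real points of $\dd$ with $v>0$.
\item[(ii)] The poles are simple, lie in $\demi\zz$, and have residues of rank at most $CN^n$.
\item[(iii)] Let $\la\in\Omega_N$ and let $S$ be an operator from a Hilbert space to $\mc C_N(W)$ with $\|S\|\leq C_1^N$. Then $M(\la)S$, viewed with values in $A^2(\dd)$, satisfies
\[\ld(M(\la)S)\leq C\big(N^{n+1}+ND_i(4N)\big),\]
where $C$ depends on $S$ only through $C_1$.
\end{itemize}
\end{prop}

The proof takes up the rest of this section.

\subsection{Preliminary estimates}
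The resolvent of $\hh^{n+1}$ has kernel $(xx')^\la G(\la;w,w')$, where off the diagonal \cite[Lem.~2.1]{GZ2}
\begin{equation}\label{G}
G(\la;w,w')=\sum_{j\geq0}c_j(\la)(vv')^jq^{-\la-2j},\qquad
c_j(\la):=\frac{\Gamma(\la+2j)}{2\pi^{n/2}j!\,\Gamma(s+j+1)},
\end{equation}
and $q=q(w,w'):=v+v'+(Y-Y')^2$.

\begin{lem}
For $\la\in\Omega_N$, $j\geq0$ and $\eps>0$,
\begin{equation}\label{gamma}
\frac1{|(s+1)_j|}\leq\frac{8^j}{j!},\qquad\Big|\frac{N^\la}{\Gamma(s+1)}\Big|\leq C^N,\qquad|c_j(\la)|\leq C_\eps^N(4+\eps)^j.
\end{equation}
\end{lem}
\begin{proof}
The first bound follows from $\frac{(j-1)!}{(s+1)_j}=\sum_{p<j}\binom{j-1}p\frac{(-1)^p}{s+1+p}$. By Stirling's formula and the reflection formula, $|\Gamma(\zeta)|=\cjg\zeta\cjd^{\Re\zeta}e^{O(\cjg\zeta\cjd)}$ when $\dist(\zeta,-\nn_0)\geq\frac18$. This gives $|c_0|\leq C^N$. It also gives the second bound, because $(N/\cjg\zeta\cjd)^{\Re\zeta}\leq C^N$ for $|\zeta|\leq2N$. Next, $c_j/c_0=(\la)_{2j}/(j!(s+1)_j)$ and $|(\la)_{2j}|\leq2^{N+2j}(2j)!$, so $|c_j|\leq C^{N+j}$. This suffices for $j\leq C_\eps N$. For larger $j$ we use
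\[\Big|\frac{c_{j+1}}{c_j}\Big|=\Big|\frac{(\la+2j)(\la+2j+1)}{(j+1)(s+j+1)}\Big|\leq4+\eps.\qedhere\]
\end{proof}

\begin{lem}\label{sol}
For any $\la$, the polynomials of degree less than $m$ in $\ker P(\la)$ form a space of dimension at most $2m^n$. If $S$ maps a Hilbert space to $H^\infty(2\dd)\cap\ker P(\la)$ with norm at most $C_1^N$, then $\ld(S)\leq CN^{n+1}$ as an operator with values in $A^2(\dd)$.
\end{lem}
\begin{proof}
Let $P(\la)u=0$. Impose $\pl^\alpha u(w_0)=0$ for those $|\alpha|<m$ whose order in $Y_1$ is $0$ or $1$. These are at most $2m^n$ linear conditions. The equation expresses $\pl_{Y_1}^2u$ through derivatives of order at most $2$ in the other variables. By induction on the order in $Y_1$, we get $\pl^\alpha u(w_0)=0$ for all $|\alpha|<m$, which proves the first claim. For such $u$, the Schwarz lemma gives $\sup_\dd|u|\leq2^{-m}\sup_{2\dd}|u|$. Hence $\mu_l(S)\leq C^N2^{-m}$ for $l>2m^n$, and
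\[\ld(S)\leq C\sum_{m\geq0}(m+1)^{n-1}\log(1+C^N2^{-m})\leq CN^{n+1}.\qedhere\]
\end{proof}

Choose a fundamental domain $\mc F\subset\rr^n$ of $\Gamma_i$ such that the lift of $W$ to $[0,\infty)\x\mc F$ has compact closure $\widetilde W$. Let $h$ be bounded and holomorphic in a fixed complex neighbourhood $\mc V$ of $\widetilde W$. For $F\in\mc C_N(W)$ we set
\[\cjg h,F\cjd_s:=\frac12\int_{\mc F}\!\int_0^\infty v'^shF\,dv'dY'=\frac1{2(s+1)_{2N}}\int_{\mc F}\!\int_0^\infty v'^{s+2N}\pl_{v'}^{2N}(hF)\,dv'dY'.\]
The two integrals agree for $\Re s>-1$, and the second continues the first to $\Re s>-2N-1$. By (\ref{gamma}) and the formulae of Leibniz and Cauchy,
\begin{equation}\label{pair}
|\cjg h,F\cjd_s|\leq C^N|F|_N\sup_{\mc V}|h|,\qquad\la\in\Omega_N.
\end{equation}
The poles of this pairing cancel against the denominator of $c_j$. More precisely,
\begin{equation}\label{cancel}
\frac{\cjg v'^jh,F\cjd_s}{\Gamma(s+j+1)}=\frac1{2\Gamma(s+j+2N+1)}\int_{\mc F}\!\int_0^\infty v'^{s+j+2N}\pl_{v'}^{2N}(hF)\,dv'dY'
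\end{equation}
is holomorphic in $\Re s>-2N-1$.

For $\Re\la>n$ the kernel of $R_i(\la)$ is the sum over $\Gamma_i$ of the kernel on $\hh^{n+1}$. Since $x'^{2\la+2}x'^{-n-1}dx'=\frac12v'^sdv'$, the operator in (i) is
\begin{equation}\label{images}
\sum_{\gamma\in\Gamma_i}M_\gamma(\la),\qquad M_\gamma(\la)F(w):=\cjg G(\la;w,\gamma\,\cdot),F\cjd_s.
\end{equation}

\subsection{The regular neighbourhoods}\label{regular}
We treat a single term $M_\gamma$ of (\ref{images}). On $\{w_0\}\x\gamma\widetilde W$ we have $q>2xx'$. If $\dd$, $\mc V$ and $\eps$ are small, it follows that $\Re q\geq c$ and $|vv'/q^2|\leq(4+2\eps)^{-1}$ on $2\dd\x\gamma\mc V$. By (\ref{gamma}) and (\ref{pair}), the series obtained by inserting (\ref{G}) in $M_\gamma(\la)$ converges in norm, uniformly on $\Omega_N$, and
\[\|M_\gamma(\la)\|_{\mc C_N(W)\to H^\infty(2\dd)}\leq C^N,\qquad\la\in\Omega_N.\]
By (\ref{cancel}), the only poles of the $j$-th term are those of $\Gamma(\la+2j)$. So the terms with $j\geq N$ are holomorphic in $|\la|<N+1$. Their sum converges uniformly on the circle $|\la|=N+\frac14$, hence inside it.

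Thus $M_\gamma(\la)$ is meromorphic in $|\la|<N$, with at most simple poles at the points $-p\in-\nn_0$. The residue at $-p$ involves only the functions $v^jq^{p-2j}$ with $2j\leq p$. Its range therefore consists of polynomials in $w$ of degree at most $2N$. By (\ref{P}) we have $P(\la)M_\gamma(\la)=0$ for $\Re\la>n$. This identity extends to all $\la$, and to the residues, by analytic continuation. Lemma \ref{sol} now gives (ii) and (iii) for $M_\gamma$, with the bound $CN^{n+1}$. This proves Proposition \ref{model} when $\Gamma_i=\{1\}$.

\subsection{The cusps}
The elements of $\Gamma_i$ are the $\gamma_\ell g$, with $\ell\in\Lambda$ and $g$ in a finite set of coset representatives. By Subsection \ref{regular} and (\ref{subadd}), it is enough to treat
\[M_\infty(\la):=\sum_{|\ell|>L}M_{\gamma_\ell g}(\la)\]
for one $g$ and one fixed $L$. Replacing $\mc F$ by $g\mc F$, we may assume $g=1$.

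Let $\dd_1$ be a polydisc centred at $0$, of radius $\rho\geq1$, containing the complex unit neighbourhoods of $w_0$ and $\widetilde W$. We may assume that it contains $2\dd$ and $\mc V$. Put $a:=4\sqrt{n\rho}$ and let $\mc P\subset\cc^{1+2n}$ be the polydisc of radius $2\rho+a$ centred at $0$. For $(\nu,Y,Y')\in\mc P$ we set
\[q_\ell:=\nu+(Y-\gamma_\ell Y')^2=|\ell|^2+O(1+|\ell|).\]
Fix $L$ so that $L^2\geq8\rho$ and $\Re q_\ell\geq|\ell|^2/2$ on $\mc P$ for $|\ell|>L$. The key estimate concerns
\[Z(\la;\nu,Y,Y'):=\Gamma(\la)\sum_{|\ell|>L}q_\ell^{-\la},\qquad\Re\la>\tfrac k2.\]

\begin{lem}\label{ewald}
The function $Z(\la)$ extends meromorphically to $\cc$ with values in $H^\infty(\mc P)$. Its poles are simple and lie at points $\la\leq\frac k2$ of $\demi\zz$, and the residue at $\la$ is a polynomial of degree at most $k-2\la$. Let
\[\mc I_N:=\{(\beta,\omega);\ \beta\in\nn_0^d,\ |\beta|\leq4N,\ \omega\in\theta_\beta,\ 0<|\omega|<N\}.\]
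For $\la\in\Omega_N$ there are holomorphic functions $h_0$, $h_{\beta,\omega}$ such that on $\mc P$
\begin{gather*}
N^{-\la}Z(\la)=h_0(\nu,Y,Y')+\sum_{(\beta,\omega)\in\mc I_N}\eta^\beta e^{i\omega\cdot z}\,h_{\beta,\omega}(\nu,Y'),\\
|h_0|\leq C^N,\qquad|h_{\beta,\omega}|\leq C^N(N/|\omega|)^{4N}.
\end{gather*}
\end{lem}
\begin{proof}
Put $b:=\nu+y^2+y'^2$, so that $q_\ell=b-2y\cdot A_\ell y'+(z-z'-\ell)^2$. We expand $e^{-tb+2ty\cdot A_\ell y'}$ using (\ref{eta}) and apply Poisson's formula in $\ell$. With $c_\Lambda:=\pi^{k/2}/\mathrm{vol}(\rr^k/\Lambda)$, this gives for $t>0$
\[\sum_{\ell\in\Lambda}e^{-tq_\ell}=c_\Lambda\sum_{\alpha\in\nn_0^d,\,p\geq0}t^{|\alpha|+p-\frac k2}Q_{\alpha,p}\sum_{\omega\in\theta_\alpha}e^{-\frac{|\omega|^2}{4t}+i\omega\cdot(z-z')},\]
where $Q_{\alpha,p}:=2^{|\alpha|}\eta^\alpha\eta'^\alpha(-b)^p/(\alpha!\,p!)$. Now write $N^{-\la}\Gamma(\la)q_\ell^{-\la}=\int_0^\infty\tau^{\la-1}e^{-N\tau q_\ell}d\tau$ and split the integral at $\tau=1$. For $\Re\la\geq\frac k2+1$ we obtain
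\begin{equation}\label{split}
\begin{split}
N^{-\la}Z(\la)={}&\int_1^\infty\tau^{\la-1}\sum_{|\ell|>L}e^{-N\tau q_\ell}d\tau-\sum_{|\ell|\leq L}\sum_{p\geq0}\frac{(-Nq_\ell)^p}{p!\,(\la+p)}\\
&+c_\Lambda\sum_{\alpha,p}\sum_{\omega\in\theta_\alpha}N^{|\alpha|+p-\frac k2}Q_{\alpha,p}\,e^{i\omega\cdot(z-z')}J_\omega(\la-\tfrac k2+|\alpha|+p),
\end{split}
\end{equation}
where $J_\omega(\zeta):=\int_0^1\tau^{\zeta-1}e^{-|\omega|^2/(4N\tau)}d\tau$.

The first term is entire. It is bounded by $C$ for $|\la|\leq N+1$, since $|\tau^{\la-1}|\leq e^{N\tau}$ and $\Re q_\ell-1\geq|\ell|^2/4$. The second term is meromorphic, with poles and residues of the announced form, and is bounded by $C^N$ on $\Omega_N$.

In the third term, $J_0(\zeta)=1/\zeta$, and $J_\omega$ is entire for $\omega\neq0$. We have
\begin{equation}\label{J}
|J_\omega(\zeta)|\leq e^{-\frac{|\omega|^2}{8N}}\x\begin{cases}1&\text{if }\Re\zeta\geq1,\\ (4N/|\omega|)^{4N}&\text{if }\Re\zeta\geq1-2N,\ \omega\neq0.\end{cases}
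\end{equation}
The second case follows from $\tau^{-2N}e^{-|\omega|^2/(8N\tau)}\leq(2N)!\,(8N/|\omega|^2)^{2N}$. For $|\la|\leq N+1$, the argument $\zeta$ in (\ref{split}) always has $\Re\zeta\geq1-2N$, and it has $\Re\zeta\geq1$ when $|\alpha|+p\geq2N$. On any fixed bounded set of $(\nu,Y,Y')$, and uniformly in the coset $\theta$,
\begin{equation}\label{sums}
\sum_{\alpha,p}N^{|\alpha|+p}\sup|Q_{\alpha,p}|\leq C^N,\qquad\sum_{\omega\in\theta}e^{-\frac{|\omega|^2}{8N}}\sup|e^{i\omega\cdot(z-z')}|\leq C^N.
\end{equation}
For the second sum we used $C|\omega|-\frac{|\omega|^2}{8N}\leq2(C+1)^2N-|\omega|$. These bounds justify (\ref{split}) and continue it to $|\la|<N+1$, hence to $\cc$ since $N$ is arbitrary. The poles of the third term come from $\omega=0$ and $|\alpha|+p=\frac k2-\la$, and then $\deg Q_{\alpha,p}\leq k-2\la$.

Call $(\alpha,p,\omega)$ exceptional if $|\alpha|+p<2N$ and $0<|\omega|<N$. Let $h_0$ be the right side of (\ref{split}) without the exceptional terms. By (\ref{J}), (\ref{sums}) and $|J_0|\leq8$, we have $|h_0|\leq C^N$ on $\Omega_N$.

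For fixed $\omega$, the exceptional terms add up to $e^{i\omega\cdot z}$ times a polynomial in $\eta$ of degree at most $4N$, with coefficients depending on $(\nu,Y')$. The substitution $y\mapsto A_\ell y$ preserves $b$, so it multiplies this polynomial by $e^{-i\omega\cdot\ell}$. By (\ref{eta}), only the monomials $\eta^\beta$ with $\omega\in\theta_\beta$ can occur. By (\ref{J}) and (\ref{sums}) the polynomial is bounded by $C^N(N/|\omega|)^{4N}$ on $\{|\eta_j|\leq1\}$. Its coefficients $h_{\beta,\omega}$ obey the same bound by Cauchy's formula.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{model}]
For $w\in\dd_1$ and $\Re\la>n$, formula (\ref{G}) gives
\begin{equation}\label{tail}
M_\infty(\la)F(w)=\sum_{j\geq0}\frac{v^j}{2\pi^{n/2}j!}\,\frac{\cjg v'^jZ(\la+2j;v+v',Y,Y'),F\cjd_s}{\Gamma(s+j+1)}.
\end{equation}
For $j\geq N$ and $|\la|\leq N+1$ the series defining $Z(\la+2j)$ converges. Since $|vv'/q_\ell^2|\leq\frac1{16}$, the sum over $j\geq N$ converges uniformly on $\Omega_N$ by (\ref{gamma}) and (\ref{pair}). As in Subsection \ref{regular}, it is holomorphic in $|\la|<N$. By (\ref{cancel}) and Lemma \ref{ewald}, the other terms have at most simple poles in $\demi\zz$, and their residues take values in the polynomials of degree at most $CN$. So $M_\infty(\la)$ is meromorphic with values in the operators $\mc C_N(W)\to H^\infty(\dd_1)$. It satisfies $P(\la)M_\infty(\la)=0$ by continuation, and Lemma \ref{sol} gives (ii).

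Let now $\la\in\Omega_N$. A solution $u=\sum v^ju_j(Y)$ of $P(\la)u=0$ in $\dd_1$ satisfies $4j(s+j)u_j=\Delta_Yu_{j-1}$. Hence $u=E(\la)u_0$, where
\[E(\la)f:=\sum_{j\geq0}\frac{v^j\Delta_Y^jf}{4^jj!\,(s+1)_j}.\]
If $f$ is holomorphic with $|f|\leq1$ on the polydisc of radius $\rho+a$, then $|\Delta_Y^jf|\leq n^j(2j)!\,a^{-2j}$ on the polydisc of radius $\rho$. By (\ref{gamma}) the $j$-th term is then at most $(8n\rho/a^2)^j=2^{-j}$. Thus $|E(\la)f|\leq2$ on $\dd_1$, and $P(\la)E(\la)f=0$.

At $v=0$ only the term $j=0$ of (\ref{tail}) remains. Lemma \ref{ewald} with $\nu=v'$ therefore gives
\[M_\infty(\la)F=\frac{N^\la}{2\pi^{n/2}\Gamma(s+1)}\Big(E(\la)\cjg h_0,F\cjd_s+\sum_{\mc I_N}\cjg h_{\beta,\omega},F\cjd_s\,E(\la)(\eta^\beta e^{i\omega\cdot z})\Big).\]
The prefactor is at most $C^N$ by (\ref{gamma}). By (\ref{pair}), the first term has norm at most $C^N$ and takes values in $\ker P(\la)$, so Lemma \ref{sol} applies to it. Each other term has rank at most one and norm at most $C^N(N/|\omega|)^{4N}$. From (\ref{subadd}) we deduce
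\[\ld(M_\infty(\la)S)\leq CN^{n+1}+CN\sum_{(\beta,\omega)\in\mc I_N}\Big(1+\log\frac N{|\omega|}\Big).\]
Choose $\eps_0\in(0,1)$ so that each coset of $\Lambda^*$ has at most one point in $\{|\omega|<\eps_0\}$. A coset has at most $Ct^k$ points in $\{|\omega|\leq t\}$ when $t\geq\eps_0$. Fix $\beta$. By a dyadic decomposition, the points with $\eps_0\leq|\omega|<N$ contribute at most
\[C\sum_{j\geq0}(j+1)(2^{-j}N)^k\leq CN^k\]
to the sum. A point with $0<|\omega|<\eps_0$ exists only if $\theta_\beta\neq0$, and it contributes $1+\log N+\log^+(1/\|\theta_\beta\|)$. There are $O(N^{n-k})$ indices $\beta$, so the sum is at most $CN^n+D_i(4N)$. This proves (iii).
\end{proof}

\section{Bounds on resonances}

\subsection{The upper bound}
\begin{proof}[Proof of Theorem \ref{upper}]
For $\Re\la>n$ we define on $L^2(X)$
\[\mc E(\la):=\sum_i\chi_i^LR_i(\la)\chi_i,\qquad\mc K(\la):=\sum_i[\Delta_X,\chi_i^L]R_i(\la)\chi_i.\]
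By (\ref{partition}), $(\Delta_X-\la(n-\la))\mc E(\la)=1+\mc K(\la)$. The functions $|\nabla\chi_i^L|$ and $\Delta_X\chi_i^L$ are bounded uniformly in $N$. For real $\la>n$, both $\|R_i(\la)\|$ and $\|\nabla R_i(\la)\|^2$ are at most $(\la(\la-n))^{-1}$. So we can fix $\la_0\in\frac14+\nn$ with $\la_0>n$, independent of $N$, such that
\begin{equation}\label{small}
\|\mc K(\la_0)\|_{L^2\to L^2}\leq\demi.
\end{equation}

\emph{Reduction to holomorphic functions.} Let $O'$ be a small closed ball in the interior of $\mc O$, and set $W_i:=V_i\cap(O'\cup\bigcup_jS_j)$. This compact set is disjoint from $S_i$. We apply Proposition \ref{model} with $W=W_i$ at a lift of each point of $S_i$. By compactness we obtain finitely many polydiscs $\dd_{i,p}$, with operators $M_{i,p}(\la)$, such that $\dd_{i,p}\cap\bar H$ projects injectively into $U_i$ and the sets $\frac12\dd_{i,p}\cap\bar H$ cover $S_i$. Let $\psi_{i,p}$ be admissible functions supported in these last sets, with $\sum_p\psi_{i,p}=1$ on $S_i$. With $\mc H:=\bigoplus_{i,p}A^2(\dd_{i,p})$, we define for $u\in\mc H$
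\begin{gather*}
\mc B(\la)u:=\sum_{i,p}\psi_{i,p}\,x_i^{\la+2}[P(\la),\chi_i^L]u_{i,p},\\
\mc A(\la)f:=\big(M_{i,p}(\la)(x_i^{-\la-2}\chi_if)\big)_{i,p},\qquad\mc T(\la):=\mc A(\la)\mc B(\la).
\end{gather*}
Here $\mc A(\la)f\in\mc H$ is defined when $x_i^{-\la-2}\chi_if\in\mc C_N(W_i)$ for all $i$. For such $f$ and $\Re\la>n$, we have $f\in L^2(X)$, and (\ref{P}) and Proposition \ref{model}(i) give
\begin{equation}\label{BA}
\mc B(\la)\mc A(\la)f=\mc K(\la)f.
\end{equation}

For $|\la|\leq N$, the functions $(x_j/x_i)^{\la+2}$ are holomorphic and bounded by $C^N$ in fixed complex neighbourhoods of $S_j\cap V_i$. By (\ref{rules}), the map $u\mapsto x_i^{-\la-2}\chi_i\mc B(\la)u$ is thus bounded by $C^N$ from $\mc H$ to $\mc C_N(W_i)$, and it is holomorphic in $\la$. The restriction $A^2(2\dd)\to A^2(\dd)$ is trace class. Hence $\mc T(\la)$ is a meromorphic family of trace class operators on $\mc H$ in $\{|\la|<N\}$, with simple poles in $\demi\zz$ of rank $O(N^n)$. The function
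\[\Xi_N(\la):=\det(1+\mc T(\la))\]
is meromorphic there. By Proposition \ref{model}(iii) and (\ref{subadd}), for $\la\in\Omega_N$ with $|\la|<N$,
\begin{equation}\label{detup}
\log|\Xi_N(\la)|\leq\ld(\mc T(\la))\leq CB_N,\qquad B_N:=N^{n+1}+ND_X(4N).
\end{equation}

Suppose $\mc T(\la_0)u=\zeta u$ with $\zeta\neq0$ and $u\neq0$. Then $\mc B(\la_0)u\neq0$, and by (\ref{BA}) it is an $L^2$ eigenfunction of $\mc K(\la_0)$ with eigenvalue $\zeta$. So $|\zeta|\leq\demi$ by (\ref{small}), which implies $|1+\zeta|\geq(1+|\zeta|)^{-2}$. Taking the product over the eigenvalues and using Weyl's inequality, we get
\begin{equation}\label{detlow}
\log|\Xi_N(\la_0)|\geq-2\ld(\mc T(\la_0))\geq-CB_N.
\end{equation}
In particular $(1+\mc T(\la))^{-1}$ is meromorphic in $\{|\la|<N\}$, with poles of finite rank.

\emph{Multiplicities.} Let $f\in\mc C_N(O')$ and let $\la$ be close to $\la_0$. Put $u:=(1+\mc T)^{-1}\mc Af$ and $f_1:=f-\mc Bu$. Then $\mc Af_1=u$, so $(1+\mc K)f_1=f$ by (\ref{BA}), and $R(\la)f=\mc E(\la)f_1$.

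The ball $\mc O$ lies in $V_1$ and meets no $S_j$. We apply Proposition \ref{model} with $W=W_1$ at an interior point of $\mc O\setminus O'$, and call $M_0$ the resulting operator. On a small ball $O$ around that point,
\begin{equation}\label{res}
R(\la)f=x_1^\la M_0(\la)\,x_1^{-\la-2}\chi_1\big(f-\mc B(\la)(1+\mc T(\la))^{-1}\mc A(\la)f\big).
\end{equation}
This identity between operators $\mc C_N(O')\to L^2(O)$ extends to $|\la|<N$.

Fix $\la_1$ in this disc. For a meromorphic family of operators $S(\la)$, let $\pol(S)$ be the dimension of the space of polar parts at $\la_1$ of $S(\la)f(\la)$, where $f$ runs over the holomorphic germs. It is the codimension of the space of germs $f$ for which $Sf$ is holomorphic. Hence $\pol$ is subadditive for sums and for products. At a simple pole it is the rank of the residue.

By the theorem of Gohberg-Sigal \cite{GS}, near $\la_1$ one can write
\[1+\mc T(\la)=G_1(\la)\Big(\Pi_0+\sum_{j\geq1}(\la-\la_1)^{k_j}\Pi_j\Big)G_2(\la),\qquad\sum_j k_j=\ord_{\la_1}\Xi_N.\]
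Here $G_1,G_2$ are holomorphic and invertible, the $k_j$ are integers, and the $\Pi_j$ are finitely many disjoint projections with sum $1$, of rank one for $j\geq1$. It follows that $\pol((1+\mc T)^{-1})=\ord_{\la_1}\Xi_N+\pol(\mc T)$.

The polar coefficients of $R(\la)$ at $\la_1$ have finite rank, and their kernels are annihilated in each variable by a power of $\Delta_X-\la_1(n-\la_1)$. These kernels are therefore real analytic, so $m(\la_1)$ is unchanged if we restrict them to $O\x O'$. Taking residues with the germs $(\la-\la_1)^jf$, we see that $m(\la_1)$ is at most $\pol$ of the operator (\ref{res}). By Proposition \ref{model}(ii) we conclude that
\begin{equation}\label{mult}
m(\la_1)\leq\ord_{\la_1}\Xi_N+CN^n\,\mathbf 1_{\frac12\zz}(\la_1).
\end{equation}

\emph{Counting.} For large $R$ take $N:=\lfloor5R/4\rfloor$ and $r:=\lfloor6R/5\rfloor$. The circle $|\la-\la_0|=r$ lies in $\Omega_N\cap\{|\la|<N\}$. Jensen's formula for meromorphic functions, with (\ref{detup}), (\ref{detlow}) and (\ref{mult}), gives
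\[\sum_{\la_1}m(\la_1)\log^+\frac r{|\la_1-\la_0|}\leq CB_N+CN^n\sum_{\la_1\in\frac12\zz}\log^+\frac r{|\la_1-\la_0|}\leq CB_N,\]
since the last sum is $O(r)$. Each resonance with $|\la_1-\frac n2|\leq R$ has weight at least $\log\frac{11}{10}$ on the left. Thus $N(R)\leq CB_N$, and $4N\leq5R$.
\end{proof}

\subsection{The lower bounds}
Let $1\leq k<n$. Let $\Sigma=\Gamma\backslash\hh^{k+1}$ be a non-compact manifold of finite volume whose cusp groups are lattices of translations, and let $\varrho:\Gamma\to O(d)$ be a homomorphism with abelian image. In polar coordinates around $\hh^{k+1}\subset\hh^{n+1}$ the metric is
\[dr^2+\cosh^2r\,g_{\hh^{k+1}}+\sinh^2r\,g_{S^{d-1}}.\]
We let $\Gamma$ act on $\hh^{n+1}$, using $\varrho$ on the last factor, and call $X_\varrho$ the quotient. It has infinite volume. Its convex core is $\Sigma$, whose unit neighbourhood has finite volume, so $X_\varrho$ is geometrically finite \cite{Bow}. Its cusps correspond to those of $\Sigma$. They have rank $k$, and their holonomies are the restrictions of $\varrho$.

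Let $\sigma_1,\dots,\sigma_d$ be the characters into which $\varrho$ splits, and $\sigma^\beta:=\prod\sigma_j^{\beta_j}$. On each cusp group, $\sigma^\beta(\ell)=e^{i\theta_\beta\cdot\ell}$. For a unitary character $\sigma$, let $\Delta_\sigma$ be the Laplacian on functions $\phi$ on $\hh^{k+1}$ with $\phi\circ\gamma=\sigma(\gamma)\phi$ and $|\phi|\in L^2(\Sigma)$. Let $n_\sigma(T)$ be the number of its eigenvalues in $(\frac{k^2}4,\frac{k^2}4+T^2]$.

\begin{lem}\label{sep}
On $X_\varrho$ one has $N(R)\geq\sum_{|\beta|\leq R/3}n_{\sigma^\beta}(R/3)$ for $R\geq2n$.
\end{lem}
\begin{proof}
We separate variables, as for the hyperbolic cylinder in \cite{GZ1}. Let $h$ be a spherical harmonic of degree $m$ on $S^{d-1}$ with $h\circ\varrho(\gamma)=\sigma(\gamma)^{-1}h$; when $d=1$ this means $m\in\{0,1\}$. Let $\Delta_\sigma\phi=\zeta(k-\zeta)\phi$ with $\zeta=\frac k2+it$ and $t>0$. Then $\Psi:=\phi h$ is $\Gamma$-invariant, and on functions $u(r)\Psi$ the Laplacian acts as
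\[-\mc J^{-1}\pl_r\mc J\pl_r+\frac{\zeta(k-\zeta)}{\cosh^2r}+\frac{m(m+d-2)}{\sinh^2r},\qquad\mc J:=\cosh^{k+1}r\,\sinh^{d-1}r.\]
In the variable $\tau=\tanh^2r$, the equation for the eigenvalue $\la(n-\la)$ is a Riemann equation. Its exponents are $\frac m2,\frac{2-d-m}2$ at $0$, then $\frac\la2,\frac{n-\la}2$ at $1$, and $-\frac\zeta2,\frac{\zeta-k}2$ at $\infty$. Set
\[a:=\tfrac12(\la+m-\zeta),\qquad b:=\tfrac12(\la+m+\zeta-k).\]
The solution which is regular at $r=0$ and the outgoing solution are
\begin{align*}
u_0&=\tau^{m/2}(1-\tau)^{\la/2}\,{}_2F_1(a,b;m+\tfrac d2;\tau),\\
u_+&=\tau^{m/2}(1-\tau)^{\la/2}\,{}_2F_1(a,b;s+1;1-\tau).
\end{align*}
Let $\Re\la>n$. As $r\to\infty$ we have $u_+\sim(\cosh r)^{-\la}$, and Gauss' formula gives $u_0\sim\frac{\Gamma(m+d/2)\Gamma(s)}{\Gamma(a)\Gamma(b)}(\cosh r)^{\la-n}$. This determines the constant $\mc J(u_0'u_+-u_0u_+')$. For $f\in C_0^\infty(0,\infty)$ we find
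\[R(\la)(f\Psi)=\frac{\Gamma(a)\Gamma(b)\,\Psi}{2\Gamma(m+\frac d2)\Gamma(s+1)}\int_0^\infty u_0(\min(r,r'))\,u_+(\max(r,r'))f(r')\mc J(r')\,dr',\]
because the right side is smooth, lies in $L^2$ and solves the equation. At
\[\la_1=\tfrac k2+it-m-2j,\qquad j\in\nn_0,\]
we have $a=-j$, while $b$ and $s$ are not real. So the right side has a simple pole at $\la_1$. The solutions $u_0$ and $u_+$ are proportional there, and the residue is a non-zero multiple of $u_0\Psi$ for suitable $f$.

The function $f\Psi$ is not compactly supported, so we argue by symmetry. For $\varphi\in C_0^\infty(X_\varrho)$ and $\Re\la>n$,
\begin{equation}\label{sym}
\int\varphi\,R(\la)(f\Psi)=\int f\Psi\,R(\la)\varphi.
\end{equation}
On the support of $f\Psi$ the distance $r$ is bounded, so this support is compact apart from regions $\{|y|\leq Cx,\ x\geq x_0\}$ in the cusps. In a cusp of $\Sigma$, the zero Fourier mode of $\phi$ vanishes, since $x^{k/2\pm it}\notin L^2$. The other modes are $K$-Bessel functions. Hence $f\Psi$ and all its derivatives are $O(e^{-cx})$ in these regions. Thus $f\Psi$ vanishes near $\pl\bar X_\varrho$ and decays faster than any power of $x$ in the cusps. The continuation of $R(\la)$ in \cite[Th.~1.1 and Sec.~6]{GM} holds, in each half-plane $\Re\la>-N$, between $L^2$ spaces whose weights are powers of $x$ at $x=0$ and at $x=\infty$. So the right side of (\ref{sym}) continues meromorphically, and its residue is $\int f\Psi\,\Pi\varphi$, where $\Pi$ is the residue of $R(\la)$ at $\la_1$. The operator $\Pi$ has finite rank and a symmetric kernel. Taking residues in (\ref{sym}), we conclude that $u_0\Psi$ lies in its range.

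Now let $h$ run over an orthonormal basis of spherical harmonics adapted to $\varrho$, and $\phi$ over orthonormal eigenfunctions. The functions $\Psi$ are orthogonal, so each triple $(h,j,\phi)$ contributes one to the rank of a residue. The products $|y|^{2j}h(y)$ with $m+2j\leq R/3$, where $h$ is seen as a harmonic polynomial, form a basis of the polynomials of degree at most $R/3$. So do the monomials $\eta^\beta$. Hence the characters $\sigma$ attached to the pairs $(h,j)$ are the $\sigma^\beta$ with $|\beta|\leq R/3$, with multiplicity. If also $t\leq R/3$, then $|\la_1-\frac n2|\leq\frac d2+\frac{2R}3\leq R$.
\end{proof}

\begin{lem}\label{weyl}
There are $c,T_0>0$, depending only on $\Sigma$, with the following property. Let $\sigma$ be a unitary character whose restriction $e^{i\theta\cdot\ell}$ to each cusp group is non-trivial. Then for $T\geq T_0$
\[n_\sigma(T)\geq c\,T^{k+1}+c\,T\sum_{\text{cusps}}\log^+\frac1{\|\theta\|}.\]
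\end{lem}
\begin{proof}
Let $\Sigma_0$ be the compact manifold obtained by removing the cusps $\{x>x_0\}$. In a cusp, put $u:=\log(x/x_0)$ and write $f=x^{k/2}\sum_{\omega\in\theta}f_\omega(u)e^{i\omega\cdot z}$. Up to the volume of the torus, the integral of $|f|^2$ over the cusp is $\sum\int_0^\infty|f_\omega|^2du$, and that of $|\nabla f|^2-\frac{k^2}4|f|^2$ is
\begin{equation}\label{form}
\sum_{\omega\in\theta}\Big(\int_0^\infty\big(|f_\omega'|^2+x^2|\omega|^2|f_\omega|^2\big)du-\frac k2|f_\omega(0)|^2\Big).
\end{equation}
Since $x|\omega|\geq x\|\theta\|\to\infty$, the spectrum of $\Delta_\sigma$ is discrete.

We apply the min-max principle to spaces of test functions with disjoint supports. The Dirichlet eigenfunctions of a fixed ball in $\Sigma_0$ give a space of dimension at least $cT^{k+1}$ on which the Rayleigh quotient is at most $\frac{k^2}4+T^2$. In a cusp where $l:=-\log(x_0\|\theta\|)>0$, take $\omega\in\theta$ with $|\omega|=\|\theta\|$ and the functions $f_\omega=\sin(\pi ju/l)\mathbf 1_{[0,l]}$ with $1\leq j\leq Tl/4$. We have $x|\omega|\leq1$ on their support. By (\ref{form}) their span satisfies the same bound on the Rayleigh quotient when $T\geq2$. So the number of eigenvalues at most $\frac{k^2}4+T^2$ is at least
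\[cT^{k+1}+\frac T4\sum_{\text{cusps}}\log^+\frac1{\|\theta\|}-CT.\]

It remains to bound the number of eigenvalues at most $\frac{k^2}4$ uniformly in $\sigma$. If $f$ is in the span of the corresponding eigenfunctions, (\ref{form}) gives
\[\|\nabla f\|^2_{L^2(\Sigma_0)}\leq\tfrac{k^2}4\|f\|^2_{L^2(\Sigma_0)}+\tfrac k2\|f\|^2_{L^2(\pl\Sigma_0)}.\]
The trace inequality for $|f|$ then yields $\|f\|_{H^1(\Sigma_0)}\leq C\|f\|_{L^2(\Sigma_0)}$, with $C$ independent of $\sigma$. Lift $f$ to a fixed finite family of balls and half-balls covering $\Sigma_0$. By Rellich's theorem, a space on which this inequality holds has bounded dimension. Finally $f$ is real analytic, so it is determined by its restriction to $\Sigma_0$.
\end{proof}

\begin{lem}\label{retract}
For each $k\geq1$ there are a manifold $\Sigma=\Gamma\backslash\hh^{k+1}$ as above and a homomorphism $\varpi:\Gamma\to\zz^k$ which is injective on every cusp group.
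\end{lem}
\begin{proof}
For $k=1$, take the sphere with three punctures and send the loops around them to $1,1,-2$.

In general we use a theorem of Bergeron-Haglund-Wise \cite{BHW}; see \cite{MR} for a similar application to cusps. It states that each geometrically finite subgroup of a torsion free finite index subgroup $\Gamma_0$ of $SO_0(k+1,1;\zz)$ is a retract of a finite index subgroup of $\Gamma_0$. We take $\Gamma_0$ neat, so that its cusp groups are lattices of translations. Let $\Lambda_1,\dots,\Lambda_m$ represent them, and let $p_j:G_j\to\Lambda_j$ be retractions defined on subgroups of finite index. Let $\Gamma\subset\bigcap G_j$ be normal and of finite index in $\Gamma_0$.

Each cusp group of $\Gamma$ has the form $g(\Lambda_j\cap\Gamma)g^{-1}$ with $g\in\Gamma_0$, and $\gamma\mapsto p_j(g^{-1}\gamma g)$ is injective on it. So each cusp $e$ of $\Gamma$ has a homomorphism $\varpi_e:\Gamma\to\zz^k$ which is injective on its group. The determinant of $\sum_et_e\varpi_e$ on any given cusp group is thus a non-zero polynomial in $(t_e)$. We choose integers $t_e$ at which none of these finitely many polynomials vanishes.
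\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Take $\Sigma$ and $\varpi$ from Lemma \ref{retract}.

Suppose first that $A$ has infinite image. The characters of $A$ generate an infinite, finitely generated abelian group. Let $m$ be the order of its torsion subgroup, and put $\varrho:=A\circ(m\varpi)$. The cusps of $X_\varrho$ have type $A$. A character of $\zz^k$ of infinite order is non-trivial on every subgroup of finite index. Hence each $\sigma^\beta$ is either trivial, or non-trivial on all cusp groups. Some $\sigma_j$ is non-trivial, and then for each $\beta$ one of $\sigma^\beta$, $\sigma^\beta\sigma_j$ is non-trivial. So at least $cR^d$ of the $\sigma^\beta$ with $|\beta|\leq R/3$ are non-trivial. The trivial ones do not contribute to $D_X$. Lemmas \ref{sep} and \ref{weyl} now give the lower bound.

Suppose next that $A$ has finite image. Let $\varpi^1$ be the first component of $\varpi$. For a large integer $m$, the character $\sigma:=\exp(2\pi i\varpi^1/m)$ is non-trivial on all cusp groups. The group $\Gamma':=\ker\sigma\cap\ker(A\circ\varpi)$ has finite index, and the eigenfunctions of $\Delta_\sigma$ are $L^2$ eigenfunctions on $\Gamma'\backslash\hh^{k+1}$. We apply Lemma \ref{sep} to $\Gamma'$ and the trivial homomorphism $\varrho=A\circ\varpi|_{\Gamma'}$. With Lemma \ref{weyl} this gives $N(R)\geq cR^dn_\sigma(R/3)\geq cR^{n+1}$. The cusps have type $A$, and $D_X=0$.

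For the last assertion, Lemma \ref{comm} shows that $D_X(R)=O(R^n)$ is equivalent to $D_A(R)=O(R^n)$ when $X$ has cusps, all of type $A$. One implication is then Theorem \ref{upper}, and the other follows from the examples just constructed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wild}]
Choose powers of two $q_1=2,q_2,\dots$ with $q_{j+1}\geq q_j^2e^{\Phi(3q_j)}$, and set
\[\vartheta_1:=\sum_{j\text{ odd}}q_j^{-1},\qquad\vartheta_2:=\sum_{j\text{ even}}q_j^{-1}.\]
The numbers $\vartheta_1$, $\vartheta_2$ and $\vartheta_1+\vartheta_2$ are irrational, since their binary expansions are infinite and have unbounded gaps. Let $\Sigma$ be the sphere with three punctures, so that $k=1$ and $d=n-1\geq2$. Let $\varrho:\Gamma\to SO(2)\subset SO(d)$ send the loops around the punctures to the rotations by $2\pi\vartheta_1$, $2\pi\vartheta_2$ and $-2\pi(\vartheta_1+\vartheta_2)$. Let $\sigma_1$ be one of its two non-trivial characters. All positive powers of $\sigma_1$ are non-trivial on the three cusp groups.

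Let $3q_j\leq R<3q_{j+1}$. If $\vartheta$ is the one of $\vartheta_1,\vartheta_2$ which contains the term $q_j^{-1}$, then $\dist(q_j\vartheta,\zz)\leq2q_j/q_{j+2}$. So $\sigma_1^{q_j}$ has $\|\theta\|\leq Cq_j/q_{j+2}$ in one cusp. We keep only this character in Lemma \ref{sep} and apply Lemma \ref{weyl}. For large $R$ we obtain
\[N(R)\geq cR\log\frac{q_{j+2}}{Cq_j}\geq cR\,\Phi(3q_{j+1})\geq\Phi(R).\qedhere\]
\end{proof}

\begin{thebibliography}{99}
\bibitem{BHW} N. Bergeron, F. Haglund, D. Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. London Math. Soc. 83 (2011), 431--448.
\bibitem{B} D. Borthwick, \emph{Upper and lower bounds on resonances for manifolds hyperbolic near infinity}, Comm. PDE 33 (2008), 1507--1539.
\bibitem{BG} D. Borthwick, C. Guillarmou, \emph{Upper bounds for the number of resonances on geometrically finite hyperbolic manifolds}, J. Eur. Math. Soc. 18 (2016), 997--1041.
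\bibitem{Bow} B. Bowditch, \emph{Geometrical finiteness for hyperbolic groups}, J. Funct. Anal. 113 (1993), 245--317.
\bibitem{CV} C. Cuevas, G. Vodev, \emph{Sharp bounds on the number of resonances for conformally compact manifolds with constant negative curvature near infinity}, Comm. PDE 28 (2003), 1685--1704.
\bibitem{E} P. Ewald, \emph{Die Berechnung optischer und elektrostatischer Gitterpotentiale}, Ann. Physik 64 (1921), 253--287.
\bibitem{F} D. Fried, \emph{The zeta functions of Ruelle and Selberg I}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986), 491--517.
\bibitem{GS} I. Gohberg, E. Sigal, \emph{An operator generalization of the logarithmic residue theorem and the theorem of Rouch\'e}, Math. USSR Sb. 13 (1971), 603--625.
\bibitem{G} C. Guillarmou, \emph{Resonances on some geometrically finite hyperbolic manifolds}, Comm. PDE 31 (2006), 445--467; arXiv:math/0412064.
\bibitem{GM} C. Guillarmou, R. Mazzeo, \emph{Resolvent of the Laplacian on geometrically finite hyperbolic manifolds}, Invent. Math. 187 (2012), 99--144.
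\bibitem{GZ1} L. Guillop\'e, M. Zworski, \emph{Upper bounds on the number of resonances for non-compact Riemann surfaces}, J. Funct. Anal. 129 (1995), 364--389.
\bibitem{GZ2} L. Guillop\'e, M. Zworski, \emph{Polynomial bounds on the number of resonances for some complete spaces of constant negative curvature near infinity}, Asymptotic Anal. 11 (1995), 1--22.
\bibitem{H} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.
\bibitem{MR} B. Martelli, A. Reid, \emph{The Dirac operator on cusped hyperbolic manifolds}, arXiv:2212.06811.
\bibitem{PP} S. Patterson, P. Perry, \emph{The divisor of Selberg's zeta function for Kleinian groups}, Duke Math. J. 106 (2001), 321--390.
\bibitem{SS} E. Seiler, B. Simon, \emph{An inequality among determinants}, Proc. Nat. Acad. Sci. USA 72 (1975), 3277--3278.
\bibitem{S} A. Selberg, \emph{Remarks on the distribution of poles of Eisenstein series}, Israel Math. Conf. Proc. 3 (1990), 251--278.
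\bibitem{V} A. Vasy, \emph{Microlocal analysis of asymptotically hyperbolic and Kerr-de Sitter spaces}, Invent. Math. 194 (2013), 381--513.
\end{thebibliography}

\end{document}
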